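\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[A Faber-Krahn inequality for minimal submanifolds]{A sharp Faber-Krahn inequality for minimal submanifolds in positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We estimate the first Dirichlet eigenvalue of a minimal submanifold in terms of its volume, assuming that the ambient manifold has sectional curvature at least $1$. In every dimension, the estimate is optimal in codimensions $1$ and $2$. In particular, in these codimensions the totally geodesic cap is the unique minimizer of the first eigenvalue among minimal submanifolds of the round sphere with prescribed volume, for every volume up to that of a hemisphere.
\end{abstract}

\maketitle

\section{Introduction}

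Among all domains of a given volume in the unit sphere $S^n$, a spherical cap has the lowest first Dirichlet eigenvalue. It is natural to ask whether the cap remains optimal when arbitrary $n$-dimensional minimal submanifolds of a larger sphere are admitted as competitors. This is the spectral counterpart of the isoperimetric problem for minimal submanifolds of the sphere. We give an affirmative answer in codimensions $1$ and $2$ for all volumes up to that of a hemisphere. Our argument applies in any closed ambient manifold with sectional curvature at least $1$.

Throughout, $n \geq 2$, $m \geq 1$, and submanifolds are allowed to be immersed. We write $B^k$ for the unit ball in $\mathbb{R}^k$. For $0 < r < \pi$, let $V(r)$ be the volume of a cap of radius $r$ in $S^n$, let $\Lambda(r)$ be its first Dirichlet eigenvalue, and put
\[\tau(r) = |B^n| \, \sin^{n-1} r - V(r) \, \cot r.\]
This is the integral of the function $(\cos \rho - \cos r)/\sin r$ over the cap, $\rho$ being the distance from the center. To a closed Riemannian manifold $M$ of dimension $n+m$ we associate the number
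\[\theta = \frac{|M|}{|S^{n+m}|} \quad \text{if $m \leq 2$}, \qquad \theta = \frac{|M|}{|S^{m-1}| \, |B^{n+1}|} \quad \text{if $m \geq 2$}.\]
The two expressions agree for $m=2$, because $|S^{n+2}| = 2\pi \, |B^{n+1}|$.

\begin{theorem}
\label{integral}
Let $M$ be a closed connected manifold of dimension $n+m$ with sectional curvature at least $1$, and let $\Sigma$ be a compact $n$-dimensional minimal submanifold of $M$, with smooth or empty boundary. Suppose that $0 < r < \pi$, and that $f \in H_0^1(\Sigma)$ is a nonnegative function with $|\{f>0\}| \leq \theta \, V(r)$. Then
\[\int_\Sigma (|\nabla f|^2 - n f^2) \geq \frac{n \cot r}{\theta \, \tau(r)} \, \Big ( \int_\Sigma f \Big )^2.\]
\end{theorem}

From this we deduce a lower bound for the first Dirichlet eigenvalue $\lambda_1(\Sigma)$.

\begin{theorem}
\label{eigenvalue}
Let $M$ and $\Sigma$ be as in Theorem \ref{integral}. If $|\Sigma| \leq \theta \, V(R)$ for some $0 < R \leq \frac{\pi}{2}$, then $\lambda_1(\Sigma) \geq \Lambda(R)$.
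\end{theorem}

For $M = S^{n+1}$ and $M = S^{n+2}$ we have $\theta=1$, and both theorems hold with equality on totally geodesic caps.

\begin{corollary}
\label{round}
Let $\Sigma$ be a compact $n$-dimensional minimal submanifold of $S^{n+1}$ or $S^{n+2}$ with $|\Sigma| \leq \frac{1}{2} \, |S^n|$, and let $\Sigma^* \subset S^n$ be a cap of the same volume. Then
\[\lambda_1(\Sigma) \geq \lambda_1(\Sigma^*).\]
\end{corollary}

There are no other extremals:

\begin{theorem}
\label{rigidity}
In the setting of Corollary \ref{round}, assume that $\lambda_1(\Sigma) = \lambda_1(\Sigma^*)$. Then $\Sigma$ is an embedded totally geodesic cap.
\end{theorem}

No assumption is made on the topology or the stability of $\Sigma$, and $\Sigma$ need not lie in a hemisphere. For instance, consider an eigenfunction with eigenvalue $\lambda \geq n$ on a closed minimal hypersurface in $S^{n+1}$. By Corollary \ref{round}, each of its nodal domains has at least the volume of the cap in $S^n$ whose first eigenvalue is $\lambda$.

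For domains in $S^n$, the Faber-Krahn inequality goes back to Sperner \cite{Sperner}; see also \cite{Friedland-Hayman}. B\'erard and Meyer \cite{Berard-Meyer} extended it to domains in manifolds with a positive lower bound on the Ricci curvature, and Theorem \ref{eigenvalue} is a version of their theorem for minimal submanifolds. These results are obtained by symmetrization from a sharp isoperimetric inequality. For minimal submanifolds of Euclidean space, such an inequality was proved by Brendle \cite{Brendle1} in codimension at most $2$, by Han and Xu \cite{Han-Xu} in codimension at most $4$, and by Li, Wu, and Zhou \cite{Li-Wu-Zhou} for surfaces in any codimension. For minimal submanifolds of the sphere, Choe and Gulliver \cite{Choe-Gulliver} obtained isoperimetric inequalities which involve either a modified volume or a non-optimal constant; the survey \cite{Choe} discusses this circle of problems.

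Cheng, Li, and Yau \cite{Cheng-Li-Yau} showed in 1984 that $\lambda_1(\Sigma) \geq \Lambda(R)$ if $\Sigma$ is contained in an extrinsic ball of radius $R \leq \frac{\pi}{2}$ of a minimal submanifold of the sphere. Corollary \ref{round} reaches the same conclusion from a bound on the volume. A bound in terms of the volume also follows, for $n \geq 3$ and in any codimension, from the recent sharp $L^2$ Sobolev inequality of Case and Mengesha \cite{Case-Mengesha}. It reads $\lambda_1(\Sigma) \geq \frac{n(n-2)}{4} \, ((|S^n|/|\Sigma|)^{2/n}-1)$. At the volume of a hemisphere, the right hand side is less than $\frac{n}{2}$, while Corollary \ref{round} gives the optimal value $n$. We do not prove the sharp isoperimetric inequality in the sphere, and we do not determine the optimal eigenvalue bound when $m \geq 3$ or $R > \frac{\pi}{2}$. Theorem \ref{integral}, on the other hand, covers all radii $r < \pi$.

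Our proof avoids the isoperimetric inequality. We minimize a functional of the kind studied by Alt and Caffarelli \cite{Alt-Caffarelli}. The free boundary condition satisfied by the minimizer is what is needed to sweep out $M$ by an Alexandrov-Bakelman-Pucci argument (cf. \cite{Cabre}). Here we use Brendle's technique \cite{Brendle1}, \cite{Brendle2} of carrying out that argument on the normal bundle, and for $m=1$ we use the weight from \cite{Brendle3}. To pass from Theorem \ref{integral} to Theorem \ref{eigenvalue}, we apply the former on each superlevel set of the eigenfunction. This idea is due to Kohler-Jobin \cite{Kohler-Jobin} in the case of the torsional rigidity.

\section{Proof of Theorem \ref{integral}}

\label{main.section}

The symbols $\nabla$, $D^2$, and $\Delta$ refer to the induced metric $g$ on $\Sigma$, and $d$ is the distance in $M$. Differentiation gives
\begin{equation}
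\label{tau}
\tau'(r) = V(r) - \tau(r) \cot r = \frac{(n+1) \, |B^n|}{\sin^2 r} \int_0^r \sin^{n+1} \alpha \, d\alpha.
\end{equation}
Thus $\tau$ is an increasing diffeomorphism from $(0,\pi)$ to $(0,\infty)$. We define a continuous function $F$ on $[0,\infty)$ by $F(0)=0$ and
\[F(\theta \, \tau(r)) = \theta \, (V(r) + n \, \tau(r) \cot r).\]
From (\ref{tau}) and the identity $V' = n \, (\tau + V \cot r)$, we find $F'(\theta \, \tau(r)) = 2n \cot r$. For nonnegative functions $f \in H_0^1(\Sigma)$, we put
\[Q(f) = \int_\Sigma (|\nabla f|^2 - n f^2), \qquad \mathcal{F}(f) = Q(f) + |\{f>0\}| - F \Big ( \int_\Sigma f \Big ).\]
We will show that $\mathcal{F} \geq 0$. Theorem \ref{integral} follows from this, since a nonzero function $f$ may be normalized so that $\int_\Sigma f = \theta \, \tau(r)$.

Fix $L>0$. By Rellich's theorem, $n \int_\Sigma f^2 \leq \frac{1}{2} \int_\Sigma |\nabla f|^2 + C \, (\int_\Sigma |f|)^2$. Moreover, $|\{f>0\}|$ is lower semicontinuous under convergence almost everywhere. Hence $\mathcal{F}$ has a minimizer $u$ among the nonnegative functions in $H_0^1(\Sigma)$ with integral at most $L$. As $L$ is arbitrary, it is enough to prove that $\mathcal{F}(u) \geq 0$, and we may assume that $u \neq 0$. For the rest of this section, we define $r \in (0,\pi)$ and $\kappa \in \mathbb{R}$ by
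\[\int_\Sigma u = \theta \, \tau(r), \qquad Q(u) = n \kappa \int_\Sigma u.\]
The derivative of $b \mapsto \mathcal{F}(bu)$ at $b=1$ is nonpositive, which means that
\begin{equation}
\label{kappa}
\kappa \leq \cot r.
\end{equation}

\begin{lemma}
\label{regularity}
The function $u$ is continuous on $\Sigma$ and vanishes on $\partial \Sigma$. On the open set $\Omega = \{u>0\}$, it is smooth and satisfies $\Delta u + nu = -n\kappa$. Furthermore, there is a constant $C_0$ such that
\begin{equation}
\label{almost.min}
\int_\Sigma |\nabla u|^2 + |\Omega| \leq \int_\Sigma |\nabla f|^2 + |\{f>0\}| + C_0 \int_\Sigma |u-f|
\end{equation}
for all $f \in H_0^1(\Sigma)$ with $0 \leq f \leq \sup u$.
\end{lemma}

\textbf{Proof.}
Let $f \in H_0^1(\Sigma)$ be nonnegative. Comparing $u$ with the multiple of $f$ that has the same integral, we obtain
\begin{equation}
\label{comparison}
Q(f) \geq \Big ( \frac{\int_\Sigma f}{\int_\Sigma u} \Big )^2 \, \big ( Q(u) + |\Omega| - |\{f>0\}| \big ).
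\end{equation}
This is also true for $f=0$.

We first take $f = (u-\varepsilon \zeta)_+$, where $\zeta \geq 0$ is smooth with compact support in $\Sigma \setminus \partial \Sigma$. Then (\ref{comparison}) gives $Q(f) \geq Q(u) - C\varepsilon \int_\Sigma \zeta$. In addition, $|\nabla f| \leq |\nabla (u-\varepsilon \zeta)|$ and $u^2-f^2 \leq 2\varepsilon u \zeta$. Letting $\varepsilon \to 0$, we see that $\Delta u + nu \geq -C$ weakly. Therefore $u$ is bounded (see \cite{Gilbarg-Trudinger}, Theorems 8.17 and 8.25), and so $\Delta u \geq -C$. On each component with nonempty boundary, the weak maximum principle then gives $u \leq C \, \text{\rm dist}(\cdot,\partial \Sigma)$. Since $u$ is bounded, (\ref{almost.min}) follows from (\ref{comparison}).

Next, we take for $f$ the harmonic replacement of $u$ in a small interior ball $B_\rho$. Then (\ref{almost.min}) gives $\int_{B_\rho} |\nabla (u-f)|^2 \leq C\rho^n$. In view of the gradient estimate for harmonic functions, we have
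\[\int_{B_\sigma} |\nabla u|^2 \leq C \, \Big ( \frac{\sigma}{\rho} \Big )^n \int_{B_\rho} |\nabla u|^2 + C\rho^n\]
on concentric balls with $\sigma \leq \rho$. By iteration (see \cite{Giaquinta}, Chapter III, Lemma 2.1), $\int_{B_\sigma} |\nabla u|^2 \leq C\sigma^{n-1}$, locally uniformly in the center. Morrey's lemma shows that $u$ is continuous in the interior of $\Sigma$.

Finally, taking $f = u \pm \varepsilon \zeta$ with $\zeta \in C_c^\infty(\Omega)$ in (\ref{comparison}) yields the equation $\Delta u + nu = -n\kappa$ on $\Omega$. In particular, $u$ is smooth there. \\

The next lemma is a weak form of the free boundary condition. In order to include points of $\partial \Sigma$, we extend $\Sigma$ slightly beyond its boundary, not necessarily as a minimal submanifold, and we extend $u$ by zero.

\begin{lemma}
\label{free.boundary}
Let $\bar{x} \in \overline{\Omega} \setminus \Omega$. Suppose that $\phi$ is smooth near $\bar{x}$, that $\phi(\bar{x})=0$, and that $u \leq \phi$ at all points of $\Omega$ near $\bar{x}$. Then $|\nabla \phi(\bar{x})| \geq 1$.
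\end{lemma}

\textbf{Proof.}
Let $\psi$ be a smooth function on a small ball $B$ around $\bar{x}$ such that $\psi(\bar{x})<0$ and $\zeta = (u-\psi_+)_+$ has compact support in $B$. The set $E = \{\zeta>0\}$ is open and nonempty. Put $E_- = E \cap \{\psi \leq 0\}$ and $f = u-\zeta$. Then $\{f>0\} = \Omega \setminus E_-$. We have $f=\psi$ on $E \setminus E_-$ and $f=0$ on $E_-$, and hence
\[|\nabla u|^2 - |\nabla f|^2 \geq 2 \, \langle \nabla \psi,\nabla \zeta \rangle - |\nabla \psi|^2 \, 1_{E_-}\]
almost everywhere in $B$. We insert this into (\ref{almost.min}) and integrate by parts, with the result that
\begin{equation}
\label{barrier}
\int_{E_-} (1-|\nabla \psi|^2) \leq \int_E (2\Delta \psi + C_0) \, \zeta.
\end{equation}
Assuming that $|\nabla \phi(\bar{x})|<1$, we will construct a function $\psi$ which violates (\ref{barrier}). Let $\rho$ be the intrinsic distance from $\bar{x}$.

\textit{Case 1:} Assume that $0 < |\nabla \phi(\bar{x})| < 1$. Choose $\delta>0$ with $(1+\delta) \, |\nabla \phi(\bar{x})| < 1$, and set
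\[\psi = (1+\delta) \, \phi - K\phi^2 + \rho^2 - \varepsilon^2.\]
Taking first $K$ large and then $B$ small, we can arrange that $2\Delta \psi + C_0 < 0$, $|\nabla \psi| < 1$, and $K \, |\phi| \leq \delta$ on $B$. On $B \cap \Omega$ we have $\phi \geq u > 0$, and so $\psi \geq u + \rho^2 - \varepsilon^2$. Thus $\zeta$ has compact support in $B$ if $\varepsilon>0$ is small. The left hand side of (\ref{barrier}) is nonnegative and the right hand side is negative, a contradiction.

\textit{Case 2:} Assume that $\nabla \phi(\bar{x}) = 0$. Let $\chi$ be a smooth function on $[0,\infty)$ which is constant near $0$, negative on $[0,1)$, and given by $\chi(t) = 1-t^{-n}$ for $t \geq 1$. Fix $b>0$ with $b \sup |\chi'| \leq \frac{1}{2}$. Let $B$ have radius $2\varepsilon$, and set $\psi = b\varepsilon \, \chi(\rho/\varepsilon)$. Since $u \leq C\varepsilon^2$ on $B$, the function $\zeta$ has compact support in $B$ if $\varepsilon$ is small. For $\varepsilon < \rho < 2\varepsilon$, we compute
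\[\Delta \psi = -2nb \, \varepsilon^{-1} \, (\rho/\varepsilon)^{-n-2} + O(\varepsilon).\]
Hence $2\Delta \psi + C_0 < 0$ on $E \setminus E_-$ for small $\varepsilon$. On $E_-$, we have $1-|\nabla \psi|^2 \geq \frac{3}{4}$ and $(2\Delta \psi + C_0) \, \zeta = O(\varepsilon)$. Once again, (\ref{barrier}) fails. \\

We now use $u$ to sweep out the ambient manifold. For $x \in \overline{\Omega}$ and $s \in [0,\pi]$, let
\[w(x,s) = \cos s - u(x) \sin s, \qquad c(s) = \cos s + \kappa \sin s.\]
By Lemma \ref{regularity}, $\Delta w + nw = nc$ on $\Omega$. Put $s_*(x) = \pi - 2\arctan u(x)$. Then
\[U := \{(x,s) \in \Omega \times (0,\pi): w(x,s) > -1\} = \{(x,s): x \in \Omega, \, 0 < s < s_*(x)\},\]
and $-\partial_s w = \sin s + u \cos s > 0$ on $U$. We abbreviate $h = w^2 + |\nabla w|^2$.

Fix a number $a \in (0,1)$ such that $\{h=a^2\}$ has measure zero in $U$. Only countably many values of $a$ are excluded by this. On the subset of $U$ where $|w|<a$, we define $\ell = \arccos(w/a) \in (0,\pi)$. Note that $1-|\nabla \ell|^2 = (a^2-h)/(a^2-w^2)$. Let
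\[N = \{(x,s,y): (x,s) \in U, \, h(x,s) < a^2, \, y \in T_x^\perp \Sigma, \, |y|=1\}.\]
This is a manifold of dimension $n+m$, and we equip it with the measure $d\text{\rm vol}(x) \, ds \, dy$. (For $m=1$, $dy$ is the counting measure.) We define a smooth map $\Phi: N \to M$ by
\[\Phi(x,s,y) = \exp_x(\ell \, e), \qquad e = -\nabla \ell + \sqrt{1-|\nabla \ell|^2} \; y,\]
and a closed subset of $N$ by
\[A = \{(x,s,y) \in N: \text{$a \cos d(x',\Phi(x,s,y)) \leq w(x',s)$ for all $x' \in \Omega$}\}.\]

\begin{lemma}
\label{covering}
The set $\Phi(A)$ has full measure in $M$.
\end{lemma}

\textbf{Proof.}
By Toponogov's theorem, either $\text{\rm diam}(M) < \pi$ or $M$ is the round sphere. In both cases, almost every point $\xi \in M$ satisfies $0 < d(\cdot,\xi) < \pi$ on $\Sigma$. Fix such a point. The minimum of $w(\cdot,s) - a \cos d(\cdot,\xi)$ over $\overline{\Omega}$ is positive for $s=0$ and negative for $s=\pi$. So it vanishes for some $\bar{s} \in (0,\pi)$. Let $\bar{x} \in \overline{\Omega}$ be a point where it is attained. Choose a minimizing geodesic from $\bar{x}$ to $\xi$, with unit initial velocity $\bar{e}$ and midpoint $\xi'$. The function $\tilde{d} = d(\cdot,\xi') + d(\xi',\xi)$ is smooth near $\bar{x}$. It satisfies $d(\cdot,\xi) \leq \tilde{d} < \pi$ there, and it agrees with $d(\cdot,\xi)$ at $\bar{x}$.

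Suppose that $\bar{x} \notin \Omega$. Then Lemma \ref{free.boundary} applies to $\phi = (\cos \bar{s} - a \cos \tilde{d})/\sin \bar{s}$. This is impossible, since
\[|\nabla \phi(\bar{x})|^2 \leq \frac{a^2 \sin^2 \tilde{d}(\bar{x})}{\sin^2 \bar{s}} = \frac{a^2 - \cos^2 \bar{s}}{\sin^2 \bar{s}} < 1.\]
Therefore $\bar{x} \in \Omega$. Since $|w(\bar{x},\bar{s})| < a$, the point $(\bar{x},\bar{s})$ belongs to $U$, and $\ell$ is defined near it. The function $\tilde{d} - \ell(\cdot,\bar{s})$ has a local minimum at $\bar{x}$, with value $0$. Hence $\xi = \exp_{\bar{x}}(\ell \, \bar{e})$, and the tangential part of $\bar{e}$ is $-\nabla \ell$. In particular, $h(\bar{x},\bar{s}) \leq a^2$. If the inequality is strict, then $\xi \in \Phi(A)$. Otherwise, $\xi$ lies in the image of the null set $\{h=a^2, \, |w|<a\}$ under the smooth map $(x,s) \mapsto \exp_x(-\ell \, \nabla \ell)$. As $\dim M \geq n+1$, this image has measure zero. \\

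\begin{lemma}
\label{Jacobian}
At every point of $A$, we have $c \geq 0$ and
\[|\det D\Phi| \leq a^{-n-1} \, \Big ( 1-\frac{h}{a^2} \Big )^{\frac{m-2}{2}} \, (-\partial_s w) \, c^n.\]
\end{lemma}

\textbf{Proof.}
Let $(\bar{x},\bar{s},\bar{y}) \in A$. The definition of $A$ implies that $d(\cdot,\Phi(\bar{x},\bar{s},\bar{y})) \geq \ell(\cdot,\bar{s})$ on $\Sigma$ near $\bar{x}$. In particular, the geodesic which defines $\Phi(\bar{x},\bar{s},\bar{y})$ is minimizing. To stay away from the cut locus, we shorten it. For small $\delta>0$, put
\[\Phi_\delta(x,s,y) = \exp_x((\ell-\delta) \, e), \qquad w_\delta = \cos(\ell-\delta), \qquad \bar{\xi} = \Phi_\delta(\bar{x},\bar{s},\bar{y}).\]
The function $k(x,\xi) = \cos d(x,\xi)$ is smooth near $(\bar{x},\bar{\xi})$, and the geodesics which define $\Phi_\delta$ are minimizing for $(x,s,y)$ near $(\bar{x},\bar{s},\bar{y})$. By the triangle inequality, $w_\delta(\cdot,\bar{s}) - k(\cdot,\bar{\xi})$ is nonnegative on $\Sigma$ near $\bar{x}$, and it vanishes at $\bar{x}$. Its Hessian $S_\delta$ at $\bar{x}$ is thus nonnegative. The Hessian comparison theorem shows that the ambient Hessian of $k(\cdot,\bar{\xi})$ is at least $-k$ times the metric. Since $\Sigma$ is minimal, this gives $\Delta k \geq -nk$, and so
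\begin{equation}
\label{trace}
0 \leq \text{\rm tr} \, S_\delta \leq \Delta w_\delta + n w_\delta.
\end{equation}

Let $\bar{\nabla} k$ be the ambient gradient of $k$ in the first variable. Using local orthonormal frames of $T\Sigma$ and $T^\perp \Sigma$, we regard $(k,\bar{\nabla} k)$ as a point of $S^{n+m} \subset \mathbb{R}^{n+1} \times \mathbb{R}^m$. We write it as $(p,\sqrt{1-|p|^2} \; \omega)$, where $p = (k,\nabla k) \in B^{n+1}$ and $\omega \in S^{m-1}$. In these variables, the volume form of $S^{n+m}$ is $(1-|p|^2)^{\frac{m-2}{2}} \, dp \, d\omega$. For fixed $x$, the map $\xi \mapsto (k,\bar{\nabla} k)$ is the composition of $\exp_x^{-1}$ with the exponential map of $S^{n+m}$. By Bishop's theorem, its Jacobian is at least $1$. In other words,
\begin{equation}
\label{Bishop}
|\det D_\xi (p,\omega)| \geq (1-|p|^2)^{-\frac{m-2}{2}}.
\end{equation}
Near $(\bar{x},\bar{s},\bar{y})$, we have the identities
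\[p(x,\Phi_\delta(x,s,y)) = (w_\delta,\nabla w_\delta), \qquad \omega(x,\Phi_\delta(x,s,y)) = y.\]
We differentiate them with respect to $s$, $x$, and $y$, in this order. At the point $(\bar{x},\bar{s},\bar{y})$, the outcome is
\[D_\xi(p,\omega) \circ D\Phi_\delta = \begin{bmatrix} \partial_s w_\delta & 0 & 0 \\ * & S_\delta & 0 \\ 0 & * & \text{\rm id} \end{bmatrix}.\]
Together with (\ref{trace}), (\ref{Bishop}), and the inequality $\det S_\delta \leq (\frac{1}{n} \, \text{\rm tr} \, S_\delta)^n$, this yields
\[|\det D\Phi_\delta| \leq (1-w_\delta^2-|\nabla w_\delta|^2)^{\frac{m-2}{2}} \, |\partial_s w_\delta| \, \Big ( \frac{\Delta w_\delta + nw_\delta}{n} \Big )^n.\]
As $\delta \to 0$, we have $\Phi_\delta \to \Phi$ and $w_\delta \to w/a$ smoothly near the given point. Since $\Delta w + nw = nc$, both assertions follow. \\

It remains to estimate the integral
\[J = \int_U (-\partial_s w) \, c_+^n \, d\text{\rm vol}(x) \, ds\]
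from below and from above.

\begin{lemma}
\label{lower}
We have $J \geq \theta \, |B^{n+1}|$.
\end{lemma}

\textbf{Proof.}
By Lemma \ref{covering}, Lemma \ref{Jacobian}, and the area formula,
\[a^{n+1} \, |M| \leq |S^{m-1}| \int_{U \cap \{h<a^2\}} \Big ( 1-\frac{h}{a^2} \Big )^{\frac{m-2}{2}} \, (-\partial_s w) \, c_+^n\]
for all but countably many $a \in (0,1)$. If $m \geq 2$, the right hand side is at most $|S^{m-1}| \, J$, and we let $a \to 1$. If $m=1$, we multiply by $(1-a^2)^{-\frac{1}{2}}$ and integrate over $a$. We have
\[\int_{\sqrt{h}}^1 \frac{a \, da}{\sqrt{(a^2-h)(1-a^2)}} = \frac{\pi}{2} \quad \text{for $h<1$}, \qquad \int_0^1 \frac{a^{n+1} \, da}{\sqrt{1-a^2}} = \frac{\pi \, |B^{n+1}|}{|S^{n+1}|}.\]
Therefore $\pi \, \theta \, |B^{n+1}| \leq \pi J$. \\

\begin{lemma}
\label{upper}
We have
\[J \leq \theta \, |B^{n+1}| + \mathcal{F}(u) \int_0^\pi c_+^n \, \sin s \, ds.\]
\end{lemma}

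\textbf{Proof.}
We begin by showing that
\begin{equation}
\label{tail}
\int_{s_*(x)}^\pi (-\partial_s w) \, c_+^n \, ds \geq 0
\end{equation}
for every $x \in \Omega$. The midpoint of the interval of integration is $s_1 = \pi - \arctan u(x) > \frac{\pi}{2}$, and $-\partial_s w = \sqrt{1+u(x)^2} \, \sin(s_1-s)$. So it suffices to check that $c_+(s_1-t) \geq c_+(s_1+t)$ for $0 \leq t \leq \pi-s_1$. Write $\kappa = \cot \sigma$ with $\sigma \in (0,\pi)$, so that $c(s) = \sin(s+\sigma)/\sin \sigma$. If $c(s_1+t)>0$, then $\frac{\pi}{2} < s_1+\sigma < \pi$, and hence $c(s_1-t) - c(s_1+t) = -2c'(s_1) \sin t \geq 0$. This establishes (\ref{tail}).

Let us write $V = V(r)$ and $\tau = \tau(r)$. From (\ref{tail}) we obtain
\[J \leq \int_0^\pi (|\Omega| \sin s + \theta \tau \cos s) \, c_+^n \, ds.\]
By the definition of $\mathcal{F}$, we have $|\Omega| = \theta \, v(\kappa) + \mathcal{F}(u)$, where $v(b) = V + n\tau \, (\cot r - b)$. Thus the lemma will follow once we know that $G(\kappa) \leq |B^{n+1}|$, where
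\[G(b) = \int_0^\pi (v(b) \sin s + \tau \cos s) \, (\cos s + b \sin s)_+^n \, ds.\]
The derivative of this function is
\[G'(b) = n \, (v(b) - \tau b) \int_0^\pi (\cos s + b \sin s)_+^{n-1} \, \sin^2 s \, ds.\]
For $b \leq \cot r$, we have $v(b) - \tau b \geq V - \tau \cot r > 0$ by (\ref{tau}). In view of (\ref{kappa}), it follows that $G(\kappa) \leq G(\cot r)$. To evaluate $G(\cot r)$, we substitute $\alpha = s+r$. Then $\cos s + \cot r \sin s = \sin \alpha/\sin r$ and
\[V \sin s + \tau \cos s = |B^n| \, \sin^n r \, \sin \alpha - \tau'(r) \, \sin r \, \cos \alpha.\]
Using (\ref{tau}) once more, we arrive at
\begin{align*}
G(\cot r) &= |B^n| \int_r^\pi \sin^{n+1} \alpha \, d\alpha + \frac{\tau'(r) \sin^2 r}{n+1} \\
&= |B^n| \int_0^\pi \sin^{n+1} \alpha \, d\alpha = |B^{n+1}|,
\end{align*}
as required. \\

Since $c(0)=1$, the integral appearing in Lemma \ref{upper} is positive. Lemma \ref{lower} and Lemma \ref{upper} therefore imply $\mathcal{F}(u) \geq 0$, and Theorem \ref{integral} is proved.

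\section{Proof of Theorem \ref{eigenvalue}}

\label{eigenvalue.section}

The function $\Lambda$ is strictly decreasing. After passing to a component of $\Sigma$ with the lowest eigenvalue and decreasing $R$, we may assume that $\Sigma$ is connected and $|\Sigma| = \theta \, V(R)$. The boundary of $\Sigma$ is nonempty, for otherwise $f=1$ would violate Theorem \ref{integral}. Put $\lambda = \lambda_1(\Sigma) > 0$ and $\lambda_0 = \Lambda(R)$. Let $\varphi$ be the positive first eigenfunction with $\max \varphi = 1$.

In this section, integrals over subsets of $\Sigma$, including those in the definition of $Q$, are taken with respect to the measure $\theta^{-1} \, d\text{\rm vol}$. This removes the factor $\theta$ from Theorem \ref{integral}. For $0 \leq t \leq 1$, let
\[\mu(t) = \int_{\{\varphi>t\}} 1, \qquad Y(t) = \int_{\{\varphi>t\}} \varphi.\]
The level sets of $\varphi$ have measure zero, since $\Delta \varphi < 0$ in the interior. Hence $\mu$ is a decreasing homeomorphism from $[0,1]$ to $[0,V(R)]$. Moreover, $Y/\mu \geq Y(0)/\mu(0) > 0$ on $[0,1)$. Picard iteration therefore provides a unique Lipschitz function $z$ on $[0,1]$ such that
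\begin{equation}
\label{z}
z(t) = 1 - \frac{n}{\lambda} \int_t^1 \frac{Z(s)}{Y(s)} \, ds, \qquad \text{where} \quad Z(s) = \int_{\{\varphi>s\}} z(\varphi).
\end{equation}
We will also regard $t$, and hence all these quantities, as continuous functions of $\mu$. We define a function $q_0 \geq 0$ of $\mu \in (0,V(R)]$ by
\[q_0(V(r)) = \frac{\cos r}{|B^n| \sin^n r}.\]

\begin{lemma}
\label{q}
For $0 \leq t < 1$, we have $Z>0$, and the quotient $q = z/Z$ satisfies $q \geq q_0$. If $q=q_0$ at $t=0$, then equality holds in Theorem \ref{integral} for $f = z(\varphi)-z(0)$ and $r=R$.
\end{lemma}

\textbf{Proof.}
Since $z(1)=1$, the function $Z$ is positive just below $1$. Consider any $t \in [0,1)$ such that $Z>0$ on $(t,1)$, and write $\mu(t) = V(r)$. Then $z$ is strictly increasing on $[t,1]$. The function $f = (z(\varphi)-z(t)) \, 1_{\{\varphi>t\}}$ belongs to $H_0^1(\Sigma)$, and it is positive on $\{\varphi>t\}$. For almost every $s$, the flux of $-\nabla \varphi$ through $\{\varphi=s\}$ equals $\lambda \, Y(s)$. The coarea formula, equation (\ref{z}), and Fubini's theorem give
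\[\int_\Sigma |\nabla f|^2 = \lambda \int_t^1 z'(s)^2 \, Y(s) \, ds = n \int_t^1 z'(s) \, Z(s) \, ds = n \int_\Sigma z(\varphi) \, f.\]
Thus $Q(f) = n \, z(t) \int_\Sigma f$, and Theorem \ref{integral} takes the form
\[\tau(r) \, z(t) \geq \cot r \int_\Sigma f = \cot r \; (Z(t) - V(r) \, z(t)).\]
Since $r \leq \frac{\pi}{2}$, this shows that $z(t) \geq 0$, and hence $Z(t) \geq \int_\Sigma f > 0$. By continuity, $Z$ remains positive on all of $[0,1)$. In view of the definition of $\tau$, the last displayed inequality is equivalent to $q \geq q_0$. \\

We now set
\[I(t) = \int_{\{\varphi>t\}} \varphi \, z(\varphi), \qquad X = \frac{YZ}{I}.\]

\begin{lemma}
\label{ode}
As a function of $\mu \in (0,V(R)]$, the quantity $X$ is positive and of class $C^1$. It satisfies $qX \leq 1$ and
\[\frac{dX}{d\mu} = 1 - \frac{\lambda}{n} \, (1-qX)^2.\]
Moreover, $X/\mu \to 1$ as $\mu \to 0$, and $1-qX = \frac{n}{\lambda}$ at $\mu = V(R)$.
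\end{lemma}

\textbf{Proof.}
We have $dY = t \, d\mu$, $dZ = z \, d\mu$, and $dI = tz \, d\mu$. This gives the regularity of $X$ and its behavior as $\mu \to 0$, along with the formula
\[\frac{dX}{d\mu} = 1 - \Big ( 1-\frac{tZ}{I} \Big ) \Big ( 1-\frac{zY}{I} \Big ).\]
Since $z$ is increasing in $t$, we have $qX = zY/I \leq 1$. By (\ref{z}), $\lambda Y \, dz = nZ \, dt$. It follows that $d(\lambda zY - ntZ) = (\lambda-n) \, dI$ in the sense of Stieltjes measures. Integrating from $\mu=0$, we find $n \, (I-tZ) = \lambda \, (I-zY)$, that is,
\[1-\frac{tZ}{I} = \frac{\lambda}{n} \, (1-qX).\]
This yields the differential equation. Setting $t=0$ yields the last assertion. \\

We can carry out the same construction on the cap of radius $R$ in $S^n$, with its standard measure. There the solution of (\ref{z}) is given by $z(\varphi) = \cos \rho$, where $\rho$ is the distance from the center. Consequently $q=q_0$. We obtain a function $X_0$ which satisfies Lemma \ref{ode} with $\lambda_0$ and $q_0$ in place of $\lambda$ and $q$.

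\begin{lemma}
\label{final.comparison}
If $\lambda \leq \lambda_0$, then $\lambda = \lambda_0$, and $q=q_0$ at $t=0$.
\end{lemma}

\textbf{Proof.}
By Lemma \ref{q} and Lemma \ref{ode}, we have $0 \leq 1-qX \leq 1-q_0 X$. Therefore
\[\frac{d}{d\mu} (X-X_0) \geq \frac{\lambda_0}{n} \, \big [ (1-q_0 X_0)^2 - (1-q_0 X)^2 \big ] = \beta \, (X-X_0),\]
where $\beta = \frac{\lambda_0}{n} \, q_0 \, (2-q_0 X-q_0 X_0)$. So the function $(X-X_0) \, \exp(\int_\mu^{V(R)} \beta)$ is nondecreasing in $\mu$. As $\mu \to 0$, we have $\mu q_0 \to 1$, $\mu \beta \to 0$, and $X-X_0 = o(\mu)$. Hence this function tends to $0$, and it follows that $X \geq X_0$. At $\mu = V(R)$, we obtain
\[\frac{n}{\lambda} = 1-qX \leq 1-q_0 X \leq 1-q_0 X_0 = \frac{n}{\lambda_0}.\]
Since $\lambda \leq \lambda_0$, equality holds throughout. \\

Lemma \ref{final.comparison} rules out $\lambda < \lambda_0$, which proves Theorem \ref{eigenvalue}.

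\section{Proof of Theorem \ref{rigidity}}

Since $S^{n+1}$ is totally geodesic in $S^{n+2}$, we may take $M = S^{n+2} \subset \mathbb{R}^{n+3}$, so that $m=2$ and $\theta=1$. Write $|\Sigma| = V(R)$. By Theorem \ref{eigenvalue} and the strict monotonicity of $\Lambda$, a component of $\Sigma$ with eigenvalue $\Lambda(R)$ has volume at least $V(R)$. Hence $\Sigma$ is connected. Lemma \ref{q} and Lemma \ref{final.comparison} provide a function $u$ which is positive in the interior of $\Sigma$ and gives equality in Theorem \ref{integral} with $r=R$. We normalize it so that $\int_\Sigma u = \tau(R)$. Then $\mathcal{F}(u)=0$, so $u$ minimizes $\mathcal{F}$. All the constructions of Section \ref{main.section} thus apply to $u$, with $\Omega = \Sigma \setminus \partial \Sigma$. In particular, Lemma \ref{lower} and Lemma \ref{upper} give $J = |B^{n+1}|$.

\begin{lemma}
\label{flat}
On $\Omega$, the second fundamental form $I\!I$ of $\Sigma$ in $S^{n+2}$ vanishes, and $D^2 u = -(u+\kappa) \, g$.
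\end{lemma}

\textbf{Proof.}
For $0 < a \leq 1$, $(x,s) \in U$ with $h<a^2$, and a unit normal vector $y$ at $x$, we put
\[T_a = D^2 w + w \, g - \sqrt{a^2-h} \; \langle I\!I,y \rangle.\]
The trace of $T_a$ is $nc$. Let $\det_+$ be the continuous function which equals the determinant on nonnegative symmetric forms and is zero on all other symmetric forms. Then $\det_+ T_a \leq c_+^n$.

On the round sphere, $k(x,\xi) = \langle x,\xi \rangle$ and $\Phi = a^{-1} \, (wx + \nabla w + \sqrt{a^2-h} \; y)$. The form $S_\delta$ in the proof of Lemma \ref{Jacobian} therefore converges to $a^{-1} \, T_a$ as $\delta \to 0$. If we keep its determinant in that proof, we obtain $|\det D\Phi| \leq a^{-n-1} \, (-\partial_s w) \det_+ T_a$ on $A$. We now apply Lemma \ref{covering} and the area formula, and let $a \to 1$. By dominated convergence,
\[|S^{n+2}| \leq \int_{U \cap \{h<1\}} \int_{\{|y|=1\}} (-\partial_s w) \, {\det}_+ T_1 \; dy \, d\text{\rm vol}(x) \, ds \leq 2\pi J = |S^{n+2}|.\]
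Hence, for almost every $(x,s) \in U$ with $c(s)>0$, we have $h<1$ and $\det_+ T_1 = c^n$ for all $y$. The latter forces $T_1 = c \, g$. Using this for a pair of opposite normal vectors, we see that $I\!I(x) = 0$ and $D^2 w + w \, g = c \, g$. Since $\sin s > 0$, the second identity says that $D^2 u = -(u+\kappa) \, g$ at $x$.

For each $x \in \Omega$, the conditions $(x,s) \in U$ and $c(s)>0$ hold for all small $s>0$. So the two identities hold at almost every point of $\Omega$, and by continuity at every point. \\

By Lemma \ref{flat}, the immersion takes values in a great sphere $S^n \subset \mathbb{R}^{n+1}$, and the vector $\eta = (u+\kappa) \, x + \nabla u \in \mathbb{R}^{n+1}$ has vanishing differential on $\Omega$. Thus $\eta$ is constant, and $u = \langle x,\eta \rangle - \kappa$ on $\Sigma$. Here $\kappa = \cot R \geq 0$, because $u$ gives equality in Theorem \ref{integral}. Recall that $u>0$ in the interior and $u=0$ on $\partial \Sigma$. Consequently, the immersion is a local isometry from $\Sigma$ to the cap $\{x \in S^n: \langle x,\eta \rangle \geq \kappa\}$ which takes boundary to boundary. Since $\Sigma$ is compact, this is a covering map. The cap is simply connected, so the map is a diffeomorphism. Theorem \ref{rigidity} follows.

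\end{document}
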